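# Elementary groups over noncommutative rings: acylindrical hyperbolicity and non-centrality of $K_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $E(n,\mathbb Z\langle x_1,\dots,x_d\rangle)$ is acylindrically hyperbolic for all $n\ge3$ and $d\ge2$. This answers a question of Mimura and Osin. For a connected graded domain $R$, we show that $E(n,R)$ modulo its centre is acylindrically hyperbolic exactly when $R$ is neither left nor right Ore. We construct a simple domain $R$ for which $E(n,R)$ modulo its centre is not simple for any $n\ge3$. Finally, for every $n\ge4$ we give a one-relator ring $R$ such that $K_2(n,R)$ maps onto a free group of infinite rank. In particular, $K_2(n,R)$ is not central in the Steinberg group.

## 1. Introduction

Rings are associative with $1$, and $n\ge3$. The group $E(n,R)$ is generated by the elementary transvections $t_{ij}(r)=1+re_{ij}$, and $PE(n,R)$ is its quotient by its centre. For an ideal $I$, we write $GL(n,R,I)$ for the principal congruence subgroup and $E(n,R,I)$ for the normal closure in $E(n,R)$ of all $t_{ij}(r)$ with $r\in I$. The kernel of the map from the Steinberg group $St(n,R)$ to $E(n,R)$ is $K_2(n,R)$.

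Vavilov and Zhang [VZ] showed that much of the commutator calculus in $E(n,R)$ holds over every associative ring. This raises the question whether the main structure theorems for $E(n,R)$ also hold in that generality. We answer it negatively for three of them.

### What was known

**Normal subgroups.** The sandwich classification says that for every normal subgroup $N$ of $E(n,R)$ there is an ideal $I$ such that $N\ge E(n,R,I)$ and $N$ is central modulo $I$. Bass proved it in the stable range [Ba], Wilson and Golubchik for commutative rings [Wi, Go], and Vaserstein for rings finite over their centre [Va]. See [Pr] for further classes of rings.

Gerasimov [Ge] constructed rings for which $E(n,R)$ is not normal in $GL(n,R)$. His examples concern matrices outside $E(n,R)$. We know of no earlier example in which the classification fails for a normal subgroup of $E(n,R)$ itself.

**Rigidity.** The *noncommutative universal lattices* $E(n,\mathbb Z\langle x_1,\dots,x_d\rangle)$ have property (T), by Ershov and Jaikin-Zapirain [EJ]. For a finitely generated commutative ring $R$, Mimura [Mi] proved that $E(n,R)$ has the stronger property (TT)/T and is not acylindrically hyperbolic. Mimura and Osin asked whether some noncommutative universal lattice is acylindrically hyperbolic. That question, and the question of (TT)/T for these groups, are recorded as open in [Mi, Remark 4.3].

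**Centrality of $K_2$.** The stable group $K_2(R)$ is central in $St(R)$ for every ring. For $n\ge4$, centrality of $K_2(n,R)$ was proved by van der Kallen for commutative rings [vdK], by Tulenbaev for rings finite over their centre [Tu], and by Voronetsky under a local stable rank condition [Vo]. Wendt [We] showed that centrality can fail for root systems of rank two. We know of no earlier counterexample with $n\ge4$.

### New results

A *degree function* on a nonzero ring $R$ is a map $\deg\colon R\to\{0,1,2,\dots\}\cup\{-\infty\}$ such that $\deg r=-\infty$ exactly when $r=0$, and
$$\deg(rr')=\deg r+\deg r',\qquad \deg(r\pm r')\le\max(\deg r,\deg r').$$
Nonzero elements $a_1,\dots,a_m$ are *right independent* if $\deg\sum a_ir_i=\max_i\deg(a_ir_i)$ for all $r_i\in R$. *Left independence* is defined in the same way, using $\sum r_ia_i$.

**Theorem A.** *Let $R$ be a ring with a degree function whose elements of degree $0$ are central. Suppose that $R$ contains a right independent pair and a left independent pair. Let $n\ge3$, let $E(n,R)\le G\le GL(n,R)$, and let $Z$ be the centre of $G$. Then $G/Z$ is acylindrically hyperbolic. If $Z$ is finite, then $G$ is acylindrically hyperbolic too.*

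**Corollary B.** *For $n\ge3$ and $d\ge2$, the group $\Gamma=E(n,\mathbb Z\langle x_1,\dots,x_d\rangle)$ is acylindrically hyperbolic. Moreover:*

1. *$\Gamma$ has a nontrivial free normal subgroup, and the sandwich classification fails for it.*
2. *Every countable group embeds in a quotient of $\Gamma$.*
3. *$\Gamma$ has infinite commutator width. It is not boundedly generated by the set of all conjugates of elementary transvections.*
4. *$\Gamma$ does not have property (TT)/T.*

For graded domains there is an exact criterion. Recall that a domain is *right Ore* if any two nonzero principal right ideals have nonzero intersection.

**Theorem C.** *Let $R=\bigoplus_{i\ge0}R_i$ be a graded domain in which $R_0$ is a central field, and let $n\ge3$. The following are equivalent.*

1. *$R$ is neither left nor right Ore.*
2. *$PE(n,R)$ is acylindrically hyperbolic.*
3. *$E(n,R)$ has a non-central normal subgroup containing no nontrivial elementary transvection.*

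For a simple ring $R$, the sandwich classification would say that $PE(n,R)$ is simple.

**Theorem D.** *Over every field of characteristic $0$ there is a simple domain $R$, generated by four elements as an algebra, such that $PE(n,R)$ is acylindrically hyperbolic for all $n\ge3$. In particular, $PE(n,R)$ is not simple.*

The last theorem has a separate, elementary proof.

**Theorem E.** *Let $n\ge4$, let $k$ be a field or $\mathbb Z$, and put*
$$\Lambda=k\langle u_1,\dots,u_{n-1},v_1,\dots,v_{n-1}\rangle\big/(v_1u_1+\dots+v_{n-1}u_{n-1}).$$
*Then $K_2(n,\Lambda)$ maps onto the free group with basis indexed by $k^{n-1}$. In particular, it is not abelian, and so it is not central in $St(n,\Lambda)$.*

Vavilov and Zhang proved that $[GL(n-1,R,I),E(n,R)]=E(n,R,I)$ for all rings [VZ, Theorem 5]. In §6.4 we deduce from Theorem E that $n-1$ cannot be replaced by $n$, even for a free algebra.

The idea of Theorem A is that over a non-Ore ring two hyperplanes of $R^n$ can meet in $0$. A product of two transvections can therefore act on all of $R^n$ like a hyperbolic $2\times2$ matrix. The degree estimate in Lemma 3.1(a) adapts the classical argument for $GL_2$ (see [Co]). The use of projections to axes follows [BBF] and the case of $\mathrm{Out}(F_n)$ treated in [AK].

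## 2. Results from geometric group theory

Let $G$ act isometrically on a hyperbolic geodesic space with base point $o$. A loxodromic element $g$ is *WPD* if for every $\varepsilon>0$ there is $N$ such that only finitely many elements of $G$ move both $o$ and $g^No$ by at most $\varepsilon$.

**Fact 1** [Os, Theorem 1.2]. A group is acylindrically hyperbolic if and only if it is not virtually cyclic and acts on a hyperbolic space with a loxodromic WPD element.

**Fact 2.** An acylindrically hyperbolic group has a nontrivial free normal subgroup, and every countable group embeds in one of its quotients [DGO, Theorems 8.1 and 8.7]. Its space of homogeneous quasimorphisms modulo homomorphisms is infinite dimensional [BF, HO].

**Fact 3** [BBF, Theorems A and B]. Let $\mathbf Y$ be a collection of metric spaces, each isometric to $\mathbb R$. Suppose nonempty sets $\pi_A(B)\subset A$ are given for all distinct $A,B\in\mathbf Y$. Put
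$$d_A(B,C)=\operatorname{diam}\big(\pi_A(B)\cup\pi_A(C)\big).$$
Assume that for some constant $\theta$:

- **(P0)** $\operatorname{diam}\pi_A(B)\le\theta$.
- **(P1)** For distinct $A,B,C$, at most one of $d_A(B,C)$, $d_B(A,C)$, $d_C(A,B)$ exceeds $\theta$.
- **(P2)** For all $A,B$, only finitely many $C\ne A,B$ satisfy $d_C(A,B)>\theta$.

Then there is a quasi-tree $\mathcal C(\mathbf Y)$ containing disjoint isometric copies of the members of $\mathbf Y$. For $A\ne B$, the nearest point projection of $B$ to $A$ has uniformly bounded diameter. The construction is equivariant for any group that acts isometrically on the disjoint union of the members of $\mathbf Y$ and preserves the projections.

## 3. Degrees along an axis

In §§3–4, $R$ and $G$ are as in Theorem A. Let $k$ be the central subring of elements of degree at most $0$. Units have degree $0$, and a matrix commuting with all $t_{ij}(1)$ is scalar. Hence $Z=G\cap k^*$. The degree of a matrix means the largest degree of its entries.

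### 3.1. The element $g$

Let $x,y$ be right independent. Neither is central, since $xy-yx\ne0$, so both have positive degree. By induction on length, distinct words of the same length in $x,y$ are right independent. Thus the elements $a_i^0=x^iyx^{n-i}$, $2\le i\le n$, are right independent and have equal degrees. In the same way we find left independent elements $b_2^0,\dots,b_n^0$ of equal degrees.

Put $a_i=a_i^0b_2^0$ and $b_i=a_2^0b_i^0$. The $a_i$ are right independent, the $b_i$ are left independent, and all have the same degree $\ell>0$. **From now on we divide the degree function by $\ell$.** Degrees of nonzero elements are then nonnegative and lie in $\frac1\ell\mathbb Z$.

Let $a=(a_2,\dots,a_n)$ and $b=(b_2,\dots,b_n)^{T}$. For columns $u$ and rows $v$ of size $n-1$ we have
$$\deg(au)=\deg u+1,\qquad \deg(vb)=\deg v+1. \tag{1}$$
In particular $\deg(ab)=2$. Define elements of $E(n,R)$ by
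$$s=\begin{pmatrix}1&a\\0&1_{n-1}\end{pmatrix},\qquad t=\begin{pmatrix}1&0\\ b&1_{n-1}\end{pmatrix},\qquad g=st.$$

The *standard axis* is the sequence $O=(O_i)_{i\in\mathbb Z}$ with $O_{2j}=g^j$ and $O_{2j+1}=g^js$. An *axis* is a translate $A=hO=(hO_i)_i$ with $h\in G$. We put $g_A=hgh^{-1}$, so that $g_AA_i=A_{i+2}$.

A *vector* is a nonzero column or row of size $n$. For $f\in GL(n,R)$, a column $u$ and a row $v$, put
$$\deg_fu=\deg(f^{-1}u),\qquad \deg_fv=\deg(vf).$$
The rows of $f^{-1}$ are the *dual rows* of $f$. The *vectors of $f$* are its columns and its dual rows. Note that
$$\deg_fu=\max_{v\text{ dual row of }f}\deg(vu),\qquad \deg_fv=\max_{u\text{ column of }f}\deg(vu). \tag{2}$$
The columns, dual rows and vectors of an axis $A$ are those of all the matrices $A_i$. All columns and rows of size $n$ considered in §§3–4 are nonzero.

### 3.2. The position of a vector

**Lemma 3.1.** *Let $A$ be an axis.*

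*(a) For each vector $x$ there are unique real numbers $p_A(x)$ and $c_A(x)$ such that*
$$\deg_{A_i}x=c_A(x)+|i-p_A(x)|\qquad\text{for all }i\in\mathbb Z.$$
*They lie in $\frac1{2\ell}\mathbb Z$.*

*(b) If a column $u$ and a row $v$ satisfy $|p_A(u)-p_A(v)|\ge3$, then*
$$\deg(vu)=c_A(u)+c_A(v)+|p_A(u)-p_A(v)|.$$
*In particular $vu\ne0$, and $\deg(vu)=\deg_{A_i}v+\deg_{A_i}u$ for every integer $i$ between $p_A(u)$ and $p_A(v)$.*

*Proof.* Put $u_i=A_i^{-1}u$ for a column and $v_i=vA_i$ for a row. Split a vector $x$ into its first coordinate $x'$ and the remaining block $x''$.

For adjacent integers $i,j$, the matrix $A_i^{-1}A_j$ is $s^{\pm1}$ or $t^{\pm1}$. We speak of an $s$-step or a $t$-step. Each integer is incident to one step of each kind, and a step changes the degree by at most $1$.

Write $i\to j$ if $\deg x_j=\deg x_i+1$. By (1), the possibilities are as follows.

| vector | step | $x_j$ | $i\to j$ if and only if |
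|---|---|---|---|
| column | $s$ | $(u_i'\pm au_i'',\ u_i'')$ | $\deg u_i''\ge\deg u_i'$ |
| column | $t$ | $(u_i',\ u_i''\pm bu_i')$ | $\deg u_i'\ge\deg u_i''$ |
| row | $s$ | $(v_i',\ v_i''\pm v_i'a)$ | $\deg v_i'\ge\deg v_i''$ |
| row | $t$ | $(v_i'\pm v_i''b,\ v_i'')$ | $\deg v_i''\ge\deg v_i'$ |

(a) The table shows that every integer has an outgoing arrow. If $i\to j$, then $j\to i$ is impossible, so $j$ has an arrow to its other neighbour. Hence the set $J=\{i: i\to i+1\}$ is closed under adding $1$.

Since degrees are nonnegative, $J$ is neither empty nor all of $\mathbb Z$. Let $i_0$ be its least element. Then $i\to i+1$ for $i\ge i_0$, and $i\to i-1$ for $i<i_0$. Together with $|\deg x_{i_0}-\deg x_{i_0-1}|\le1$, this gives the formula with
$$p_A(x)=i_0-\tfrac12+\tfrac12(\deg x_{i_0-1}-\deg x_{i_0})\in[i_0-1,i_0].$$
Uniqueness follows by letting $i\to\pm\infty$.

(b) Choose an integer $i$ between $p_A(u)$ and $p_A(v)$, at distance at least $1$ from both. Then $u$ has an arrow into $i$ from one side, and $v$ has an arrow into $i$ from the other side. There are two cases.

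Suppose $u$ arrives by an $s$-step and $v$ by a $t$-step. Then $\deg u_i'>\deg u_i''$ and $\deg v_i'>\deg v_i''$. So the first summand of $vu=v_i'u_i'+v_i''u_i''$ has strictly larger degree than the second.

Suppose $u$ arrives by a $t$-step and $v$ by an $s$-step. Up to terms of smaller degree, $u_i=\binom0b r$ and $v_i=r'(0,a)$ for some $r,r'\in R$. So $vu=r'(ab)r$ up to terms of degree less than $\deg v_i+\deg u_i$, and $\deg(ab)=2$.

In both cases $\deg(vu)=\deg v_i+\deg u_i$. Now apply (a). ∎

We record four consequences.

**(F1)** For a column $u$ we have $p_A(g_Au)=p_A(u)+2$ and $c_A(g_Au)=c_A(u)$. Multiplying $u$ by an element of $k^*$ changes neither $p_A(u)$ nor $c_A(u)$. For $h\in G$ we have $p_{hA}(hu)=p_A(u)$ and $c_{hA}(hu)=c_A(u)$.

**(F2)** If $\deg_{A_i}x=0$, then $|p_A(x)-i|\le\frac12$, because $0$ is the least possible degree. This applies to every vector of $A_i$.

**(F3)** The values of $p_A$ on the vectors of any $f\in GL(n,R)$ differ from each other by less than $9$. Indeed, join a dual row $v$ to a column $u$ when $vu=0$. Since $n\ge3$, the resulting graph has diameter $3$. By Lemma 3.1(b), $p_A$ changes by less than $3$ along each edge.

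**(F4)** Consecutive matrices of an axis share a column.

### 3.3. Axes with a long overlap are parallel

**Lemma 3.2.** *Let $B$ be an axis and $z\in GL(n,R)$. If $\deg(B_i^{-1}zB_i)=0$ for three consecutive values of $i$, then $z\in k^*$.*

*Proof.* Let $y=B_i^{-1}zB_i\in M_n(k)$ for the middle value of $i$. For suitable signs, $ys^{\pm1}=s^{\pm1}y'$ and $yt^{\pm1}=t^{\pm1}y''$ with $y',y''\in M_n(k)$.

We have $s^{\pm1}=1\pm\sum_{j\ge2}a_je_{1j}$, and $1,a_2,\dots,a_n$ are linearly independent over the central subring $k$. Comparing coefficients gives $y'=y$ and $ye_{1j}=e_{1j}y$ for $j\ge2$. In the same way $y$ commutes with all $e_{j1}$, $j\ge2$. So $y$ is scalar, and $z=y\in k^*$. ∎

Call two axes $A,B$ *parallel* if there are $\epsilon=\pm1$ and $\alpha,\gamma\in\mathbb R$ such that
$$p_B(u)=\epsilon\,p_A(u)+\alpha,\qquad c_B(u)=c_A(u)+\gamma \tag{3}$$
for every column $u$. This is a $G$-invariant equivalence relation. Put
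$$\Pi_A(B)=\{p_A(x): x\text{ is a vector of }B\}.$$

**Lemma 3.3.** *If $\operatorname{diam}\Pi_A(B)>100$, then $A$ and $B$ are parallel.*

*Proof.* By (F3), there are $\mu\in\mathbb R$ and indices $j,j'$ such that $p_A<\mu-41$ on all vectors of $B_j$, and $p_A>\mu+41$ on all vectors of $B_{j'}$.

*Step 1: (3) holds near $\mu$.* Let $u$ be a column with $|p_A(u)-\mu|\le38$. By (2) and Lemma 3.1(b),
$$\deg_{B_j}u=c_A(u)+p_A(u)+\lambda,\qquad \deg_{B_{j'}}u=c_A(u)-p_A(u)+\lambda', \tag{4}$$
where $\lambda$ and $\lambda'$ do not depend on $u$. Put $\psi(\tau)=|j-\tau|-|j'-\tau|$. Subtracting, and applying Lemma 3.1(a) to $B$, we get
$$\psi(p_B(u))=2p_A(u)+\lambda-\lambda'.$$

By (F2), there are columns on which $p_A$ takes a value in $[\mu-38,\mu-36]$ and a value in $[\mu+36,\mu+38]$. So if $|p_A(u)-\mu|\le35$, then $\psi(p_B(u))$ is neither the maximum nor the minimum of $\psi$. It follows that $p_B(u)$ lies strictly between $j$ and $j'$.

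Let $\epsilon$ be the sign of $j'-j$. For such $u$, the left sides in (4) are
$$c_B(u)+\epsilon(p_B(u)-j)\qquad\text{and}\qquad c_B(u)+\epsilon(j'-p_B(u)).$$
Adding and subtracting the two equations gives (3), with fixed $\alpha$ and $\gamma$, for all columns with $|p_A(u)-\mu|\le35$.

*Step 2: $z=g_B^{-\epsilon}g_A$ is scalar.* Let $|p_A(u)-\mu|\le33$. Apply Step 1 to $u$ and to $g_Au$. With (F1), this gives $p_B(zu)=p_B(u)$ and $c_B(zu)=c_B(u)$. Therefore
$$\deg_{B_i}(zu)=\deg_{B_i}u\qquad\text{for all }i. \tag{5}$$

Let $J_i$ be the convex hull of the values of $p_A$ on the vectors of $B_i$. These intervals have length less than $9$ by (F3), and consecutive ones meet by (F4). Hence some $J_i$ contains $\mu$. Then all columns $u$ of $B_{i-1}$, $B_i$ and $B_{i+1}$ satisfy $|p_A(u)-\mu|<18$. By (5), $\deg(B_l^{-1}zB_l)=0$ for $l=i-1,i,i+1$. Lemma 3.2 gives $z\in k^*$.

*Step 3: (3) holds everywhere.* Every column has the form $g_A^ru$ with $r\in\mathbb Z$ and $|p_A(u)-\mu|\le1$. By Step 2, it is a $k^*$-multiple of $g_B^{\epsilon r}u$. So (F1) and Step 1 give (3) for this column. ∎

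## 4. Proof of Theorem A

### 4.1. Projections

If $A$ and $B$ are not parallel, then $\operatorname{diam}\Pi_A(B)\le100$ by Lemma 3.3.

**Lemma 4.1.** *Let $A,B$ be non-parallel axes. Then $p_B$ is constant on the set of columns $u$ with $p_A(u)\ge\sup\Pi_A(B)+3$. It is also constant on the set of columns with $p_A(u)\le\inf\Pi_A(B)-3$.*

*Proof.* Let $u,u'$ lie in the same one of these sets. By Lemma 3.1(b), $\deg(vu)-\deg(vu')$ has the same value for all dual rows $v$ of $B$. By (2), $\deg_{B_i}u-\deg_{B_i}u'$ does not depend on $i$. Hence $p_B(u)=p_B(u')$. ∎

Let $\pi_B(A)$ be the set of these two constant values. They are the limits of $p_B(u)$ as $p_A(u)\to\pm\infty$, so $\pi_B(A)$ is unchanged when $A$ is replaced by a parallel axis. Taking columns of $A_i$ with $|i|$ large and using (F2), we see that
$$\pi_B(A)\subset\Pi_B(A). \tag{6}$$

We attach a line to each parallel class. Take a copy $\mathbb R_A$ of $\mathbb R$ for each axis $A$ in the class, and identify $\tau\in\mathbb R_A$ with $\epsilon\tau+\alpha\in\mathbb R_B$ as in (3). Since $p_A$ takes more than one value on columns, $\epsilon$ and $\alpha$ are determined by $A$ and $B$. The identifications are therefore compatible.

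Let $\mathbf Y$ be the collection of these lines. We denote a line by any axis in its class. Then $\pi_B(A)$ is a well-defined subset of the line $B$. An element $h\in G$ acts by the identity map $\mathbb R_A\to\mathbb R_{hA}$. By (F1), this action is well defined and preserves projections, and $Z$ acts trivially.

### 4.2. The axioms

We verify (P0)–(P2) with $\theta=1000$. Axiom **(P0)** follows from (6) and Lemma 3.3.

For **(P1)** we prove that, for pairwise non-parallel $A,B,C$,
$$d_A(B,C)>203\quad\Longrightarrow\quad d_B(A,C)\le200. \tag{7}$$
If $d_A(B,C)>203$, then $\Pi_A(C)$ lies entirely on one side of $\Pi_A(B)$, at distance more than $3$. Let $u$ be a column of $C$. Lemma 4.1 gives $p_B(u)\in\pi_B(A)$. Thus $\Pi_B(A)$ and $\Pi_B(C)$ meet, and (7) follows.

For **(P2)**, fix $A$ and $B$. Choose a dual row $v$ of $A$ and a column $u$ of $B$. Let $\mathcal S$ contain one axis $C$ from each class with $d_C(A,B)>1000$.

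For $C\in\mathcal S$ we have $|p_C(v)-p_C(u)|>800$. Choose an integer $i(C)$ between $p_C(v)$ and $p_C(u)$, within distance $1$ of $p_C(v)$. Put
$$\nu(C)=\deg_{C_{i(C)}}v\in\tfrac1\ell\mathbb Z.$$
By Lemma 3.1(b), $0\le\nu(C)\le\deg(vu)$. So $\nu$ takes finitely many values, and it suffices to prove that $\nu$ is injective.

Let $C\ne C'$ lie in $\mathcal S$. By (7), after exchanging $C$ and $C'$ if necessary, $d_C(B,C')\le203$. Let $u'$ be a column of $C'_{i(C')}$. Then $|p_C(u')-p_C(u)|\le403$. So $p_C(u')$ lies on the same side of $p_C(v)$ as $p_C(u)$, at distance more than $397$ from $p_C(v)$. In particular, $i(C)$ lies between $p_C(v)$ and $p_C(u')$. By (2), Lemma 3.1(b) and (F2),
$$\nu(C')\ \ge\ \deg(vu')\ =\ \nu(C)+\deg_{C_{i(C)}}u'\ >\ \nu(C).$$
This proves (P2).

### 4.3. The WPD property

By Fact 3, $G/Z$ acts on the quasi-tree $\mathcal C(\mathbf Y)$. Let $L=\mathbb R_O$ be the line of the standard axis. The element $g$ translates $L$ by $2$, so it is loxodromic.

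Let $H$ be the stabiliser of $L$ in $G$. It acts on $L$ by maps $\tau\mapsto\pm\tau+\alpha$ with $\alpha\in\frac1{2\ell}\mathbb Z$. We claim that the kernel of this action is $Z$.

Suppose $h\in H$ acts trivially on $L$. Then $p_{hO}=p_O$ and $c_{hO}=c_O+\gamma$ on columns. Thus
$$\deg_{hO_i}u=\deg_{O_i}u+\gamma$$
for all $i$ and all columns $u$. Taking the minimum over $u$ gives $\gamma=0$. Taking $u$ to be a column of $hO_i$ gives $\deg(O_i^{-1}hO_i)=0$ for all $i$. By Lemma 3.2, $h\in Z$. This proves the claim, and it shows that $H/Z$ acts properly on $L$.

Now fix $o\in L$ and $\varepsilon>0$. If $h\in G$ moves $o$ and $g^No$ by at most $\varepsilon$, then the nearest point projection of $hL$ to $L$ has diameter at least $2N-4\varepsilon$. For large $N$, Fact 3 forces $hL=L$. By properness, there are only finitely many such $h$ modulo $Z$. Hence $g$ is WPD in $G/Z$, and also in $G$ when $Z$ is finite.

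Finally, $t_{12}(R)\times t_{13}(R)$ is a direct product of two infinite groups, and it embeds in $G/Z$. So neither $G/Z$ nor $G$ is virtually cyclic. Fact 1 completes the proof of Theorem A. ∎

## 5. Applications

We use the following observation twice. If a normal subgroup of $E(n,R)$ contains some $t_{ij}(r)\ne1$, then conjugation by signed permutation matrices shows that it contains $t_{12}(r)$ and $t_{13}(r)$. These generate a non-cyclic abelian group that meets the centre trivially. So such a normal subgroup is neither free nor free modulo the centre.

### Proof of Corollary B

Apply Theorem A to the usual degree. The pair $x_1,x_2$ is both left and right independent, and $Z\subset\{\pm1\}$. So $\Gamma$ is acylindrically hyperbolic.

Fact 2 gives statement 2 and a nontrivial free normal subgroup $N$. The subgroup $N$ is infinite, hence not central. It contains no $E(n,R,I)$ with $I\ne0$, by the observation above. This proves 1.

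The group $\Gamma$ is perfect and has an unbounded quasimorphism. Quasimorphisms are bounded on commutators, and each elementary transvection is a commutator. This proves 3.

By [Mi, Proposition 2.3 and §3], a group with (TT)/T is not acylindrically hyperbolic. This proves 4. ∎

### Proof of Theorem C

*1 implies 2.* Suppose that $xR\cap yR\ne0$ for all nonzero homogeneous $x,y$. Then the nonzero homogeneous elements form a right Ore set. The localisation at this set is a graded division ring, so it is a division ring or a skew Laurent polynomial ring over one. It is therefore a Noetherian domain, hence right Ore. Clearing denominators shows that $R$ is right Ore, contrary to 1.

So there are nonzero homogeneous $x,y$ with $xR\cap yR=0$. They are right independent for the degree function of the grading. A left independent pair is found in the same way. Now apply Theorem A.

*2 implies 3.* Take the preimage in $E(n,R)$ of a nontrivial free normal subgroup of $PE(n,R)$.

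*3 implies 1.* This is a known extraction argument; we follow [Pr, §4.2]. Let $R$ be right Ore and let $N$ be a non-central normal subgroup of $E(n,R)$.

If all elements $\sigma\in N$ were diagonal, each $[\sigma,t_{ij}(r)]$ would be a diagonal elementary transvection, hence trivial, and $N$ would be central. So, after conjugating by a signed permutation matrix, we find $\sigma\in N$ with $\sigma_{12}\ne0$.

Choose $r_1\ne0$ and $r_2$ with $\sigma_{11}r_1+\sigma_{12}r_2=0$. Put $\tau=t_{1n}(r_1)t_{2n}(r_2)$ and $\rho=\sigma\tau^{-1}\sigma^{-1}$. The first row of $\rho$ is $(1,0,\dots,0)$, so $\rho$ normalises the abelian group generated by all $t_{i1}(r)$. Hence $[[\rho,t_{21}(1)],t_{n1}(1)]=1$. Since $\rho\equiv\tau^{-1}$ modulo $N$, the subgroup $N$ contains
$$[[\tau^{-1},t_{21}(1)],t_{n1}(1)]=[t_{2n}(r_1),t_{n1}(1)]=t_{21}(r_1)\ne1.$$
Thus 3 fails. The left Ore case follows by passing to the opposite ring. ∎

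### Proof of Theorem D

Let $k$ be a field of characteristic $0$ and let $F=k\langle x,y\rangle$.

*The ring.* Let $T$ be the vector space with basis $[w]$ indexed by the words $w$ in $x,y$. Give it the symmetric bilinear form for which this basis is orthonormal. Let $x$ act on $T$ as the sum of the operator $[w]\mapsto[xw]$ and its adjoint. The adjoint deletes an initial $x$ and kills all other basis vectors. Define the action of $y$ in the same way. Then $x$ and $y$ are self-adjoint, and
$$w\cdot[w']=[ww']+(\text{a combination of shorter words}). \tag{8}$$
In particular, $T=F\cdot[\emptyset]$.

Let $D$ be the Weyl algebra generated by elements $P(\zeta)$ and $Q(\zeta)$, linear in $\zeta\in T$. The $P$'s commute with each other, so do the $Q$'s, and
$$P(\zeta)Q(\zeta')-Q(\zeta')P(\zeta)=\langle\zeta,\zeta'\rangle.$$
It is an increasing union of ordinary Weyl algebras, so it is simple with centre $k$. By self-adjointness, there is a derivation $\delta_x$ of $D$ with
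$$\delta_xQ(\zeta)=Q(x\zeta),\qquad \delta_xP(\zeta)=-P(x\zeta).$$
Define $\delta_y$ in the same way. Let $R$ be the smash product
$$R=\bigoplus_wDw,\qquad xd=dx+\delta_x(d),\quad yd=dy+\delta_y(d)\quad(d\in D).$$
It is generated by $x$, $y$, $P([\emptyset])$ and $Q([\emptyset])$.

*The degree.* Filter $D$ by giving degree $1$ to the generators $P([w])$ and $Q([w])$. Put
$$\deg\sum d_ww=\max_w(\deg d_w+|w|).$$
The derivations $\delta_x,\delta_y$ do not raise degrees. Hence the associated graded ring of $R$ is the free algebra on $x,y$ over the commutative polynomial ring $\operatorname{gr}D$. It follows that $\deg$ is a degree function, that the elements of degree $0$ lie in $k$, and that $x,y$ are left and right independent. So $R$ is a domain to which Theorem A applies.

*Simplicity.* Let $I$ be a nonzero ideal. Let $m$ be least such that $I$ contains a nonzero element of $\bigoplus_{|w|\le m}Dw$.

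The parts with $|w|=m$ of the elements of $I\cap\bigoplus_{|w|\le m}Dw$ form a nonzero $D$-subbimodule of $D\otimes_kF_m$. Since $D$ is central simple, this subbimodule contains $1\otimes f$ for some $f\ne0$. Choose $r=\sum_{|w|\le m}d_ww\in I$ with this top part. By minimality of $m$, the element $r$ commutes with $D$.

Suppose $m>0$. Choose $N$ such that all $d_w$ involve only generators indexed by words of length less than $N$. Put $\zeta=[x^N]$, so that $Q(\zeta)$ commutes with all $d_w$. The coefficient of the empty word in $rQ(\zeta)-Q(\zeta)r$ is then
$$\sum_{w\ne\emptyset}d_w\,Q(w\zeta)=0.$$
Let $w_0$ be a word of length $m$. Take the additive commutator of this equation with $P([w_0x^N])$. By (8), we get $d_{w_0}=0$. This holds for every $w_0$ of length $m$, contradicting $f\ne0$.

So $m=0$, $r\in k^*$, and $I=R$. ∎

## 6. Non-centrality of $K_2$

We prove Theorem E. The method is to let the Steinberg group act on a covering of a complex of vectors, a device familiar from stability theory. Here we construct the covering from an explicit cocycle with values in a free group.

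Put $m=n-1\ge3$, and assume first that $k$ is a field. Let $\Phi$ be the free group on symbols $\sigma_w$, $w\in k^m$.

### 6.1. An auxiliary ring

Let $V$ and $W$ be vector spaces with bases $\xi_1,\dots,\xi_m$ and $\eta_1,\dots,\eta_m$. Put
$$M=(V\otimes W)\Big/k\sum_i\xi_i\otimes\eta_i,\qquad S=k\oplus\bigoplus_{d\ge1}W\otimes M^{\otimes(d-1)}\otimes V.$$
Multiply tensors by concatenating them and applying the quotient map $V\otimes W\to M$ at the junction. This makes $S$ an associative graded algebra. The assignment
$$u_i\mapsto\eta_i\otimes\xi_1,\qquad v_i\mapsto\eta_1\otimes\xi_i$$
sends $\sum v_iu_i$ to $0$. So it defines a homomorphism $\Lambda\to S$. We keep the names $u_i,v_i$ for the images.

Write $\eta=(\eta_1,\dots,\eta_m)^T$ and $\xi=(\xi_1,\dots,\xi_m)$. To each nonzero column $x\in S^n$ we attach a nonzero $n\times m$ matrix $P(x)$ over $k$. Let $\bar x$ be the top homogeneous component of $x$, and let $d$ be its degree.

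- If $d=0$, put $P(x)=(x,0,\dots,0)$.
- If $d\ge1$, then $\bar x\in W^n\otimes(M^{\otimes(d-1)}\otimes V)$. Choose once and for all a linear functional on the second factor that sends $\bar x$ to a nonzero element of $W^n$. Write this element as $P(x)\eta$.

Symmetrically, a nonzero row $y$ gives a nonzero $m\times n$ matrix $Q(y)$. In degree $0$, its first row is $y$ and its other rows vanish. In positive degree, a functional on the left factors sends $\bar y$ to $\xi Q(y)$.

**Lemma 6.1.** *If $yx=0$, then $Q(y)P(x)$ is a scalar matrix.*

*Proof.* We have $\bar y\bar x=0$. If both degrees are positive, apply the two functionals to this equation. We get
$$\sum_{i,j}\big(Q(y)P(x)\big)_{ij}\,\xi_i\otimes\eta_j=0\quad\text{in }M,$$
which is the claim. If $y$ has degree $0$, then $yP(x)=0$. If $x$ has degree $0$, then $Q(y)x=0$. In both of these cases $Q(y)P(x)=0$. ∎

### 6.2. A homomorphism $K_2(n,S)\to\Phi$

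Put $P_0=\binom{1_m}{0}$, and put $f_w=\binom w1\in k^n$ for $w\in k^m$. We say that a nonzero column $x$ has

- *type $*$* if $P(x)\in k^*P_0$;
- *type $w$* if $P(x)=\lambda P_0+f_w\rho$ for some $\lambda\in k$ and some nonzero row $\rho$ of length $m$ over $k$.

A column has at most one type. Indeed, $\rho$ is the last row of $P(x)$, and $(w-w')\rho$ is scalar only if $w=w'$. Define
$$\chi(x,x')=\begin{cases}\sigma_w&\text{if $x$ has type $*$ and $x'$ has type $w$,}\\ \sigma_w^{-1}&\text{if $x$ has type $w$ and $x'$ has type $*$,}\\ 1&\text{otherwise.}\end{cases}$$

**Lemma 6.2.** *If a nonzero row annihilates the nonzero columns $x,x',x''$, then*
$$\chi(x,x')\,\chi(x',x'')=\chi(x,x'').$$

*Proof.* All three values are $1$ unless one of the columns has type $*$ and another has some type $w$. Assume that this is the case.

By Lemma 6.1, there is $Q\ne0$ such that $QP(x)$, $QP(x')$ and $QP(x'')$ are scalar. Then $QP_0$ is scalar, and so is $Qf_w\rho$ for some $\rho\ne0$. The latter matrix has rank at most $1$, and $m>1$, so $Qf_w=0$. Hence $Q$ is a nonzero multiple of $(1_m\mid-w)$, whose kernel is $kf_w$.

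It follows that every $P$ with $QP$ scalar has the form $\lambda P_0+f_w\rho$, where $\rho$ may be zero. So each of the three columns has type $*$ or type $w$. For such columns the identity is immediate. ∎

A *labelled matrix* is a matrix $h\in GL(n,S)$, with columns $h_1,\dots,h_n$, together with labels $\varphi_1,\dots,\varphi_n\in\Phi$ such that
$$\varphi_j=\varphi_i\,\chi(h_i,h_j)\qquad\text{for all }i,j.$$
Since $n\ge4$, any three columns of $h$ are annihilated by a row of $h^{-1}$. By Lemma 6.2, any one label can be prescribed arbitrarily, and it determines the others.

Let the Steinberg generator $x_{ij}(r)$ act on labelled matrices from the right, as follows. It replaces $h$ by $h\,t_{ij}(r)$, which changes only column $j$, and it keeps all labels $\varphi_l$ with $l\ne j$. The remaining label is then determined. This is a permutation, with inverse given by $x_{ij}(-r)$.

The defining relations of $St(n,S)$ are
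$$x_{ij}(r)x_{ij}(r')=x_{ij}(r+r'),\qquad [x_{ij}(r),x_{jl}(r')]=x_{il}(rr')\quad(i\ne l),$$
$$[x_{ij}(r),x_{pl}(r')]=1\quad(j\ne p,\ i\ne l).$$
Each relation involves at most two second indices. So the corresponding relator keeps at least one label. It also fixes the matrix, and therefore it acts trivially. We obtain a right action of $St(n,S)$ on labelled matrices.

This action commutes with multiplying all labels on the left by an element of $\Phi$. The labellings of the identity matrix are the constant ones, because none of its columns has type $*$. So each $\kappa\in K_2(n,S)$ acts on these labellings by $\varphi\mapsto\varphi\,\Theta(\kappa)$, and
$$\Theta\colon K_2(n,S)\to\Phi$$
is a homomorphism.

### 6.3. Proof of Theorem E

For an $m$-tuple $r$, put
$$X(r)=\prod_{i\le m}x_{in}(r_i),\qquad Y(r)=\prod_{i\le m}x_{ni}(r_i).$$
The element $X(r)$ adds $\sum_{i\le m}h_ir_i$ to the last column and keeps the first column and its label. The element $Y(r)$ adds $h_nr_i$ to column $i$ for each $i\le m$, and keeps the last column and its label.

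For $w\in k^m$, define an element of $St(n,\Lambda)$ by
$$\kappa_w=X(w)\cdot X(u)Y(v)X(-u)Y(-v)\cdot X(u)Y(-v)X(-u)Y(v)\cdot X(-w).$$
Apply its factors in order to the identity matrix. Write $f=f_w$, and regard $u$ as the column $(u_1,\dots,u_m,0)^T$. The two middle columns of the following table use only the relation $\sum v_iu_i=0$, so they are valid over $\Lambda$. The last column gives the type, over $S$, of $h_n$ after an $X$-step and of $h_1$ after a $Y$-step.

| after | $h_i$ for $i\le m$ | $h_n$ | type |
|---|---|---|---|
| $X(w)X(u)$ | $e_i$ | $f+u$ | $*$ |
| $Y(v)$ | $e_i+(f+u)v_i$ | $f+u$ | $*$ |
| $X(-u)$ | $e_i+(f+u)v_i$ | $f$ | $w$ |
| $Y(-v)$ | $e_i+uv_i$ | $f$ | $*$ |
| $X(u)$ | $e_i+uv_i$ | $f+u$ | $*$ |
| $Y(-v)$ | $e_i-fv_i$ | $f+u$ | $w$ |
| $X(-u)$ | $e_i-fv_i$ | $f$ | $w$ |
| $Y(v)$ | $e_i$ | $f$ | none |
| $X(-w)$ | $e_i$ | $e_n$ | $0\in k^m$ |

To check the types, note that the top components $u$ and $uv_1$ both have the form $P_0\eta\otimes(\text{nonzero tensor})$. For $uv_1$ this uses that $\xi_1\otimes\eta_1\ne0$ in $M$. The top components $f$ and $-fv_1$ give nonzero multiples of $(f,0,\dots,0)$.

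The last line shows that $\kappa_w\in K_2(n,\Lambda)$. Now start with all labels equal to $1$, and follow alternately the label of the first and of the last column. We begin at $e_1$, which has no type, and return to $e_1$ in the eighth line. The successive values of $\chi$ multiply to
$$1\cdot1\cdot\sigma_w\cdot\sigma_w^{-1}\cdot1\cdot\sigma_w\cdot1\cdot1=\sigma_w.$$
The final factor $X(-w)$ keeps the first label. So the composite
$$K_2(n,\Lambda)\to K_2(n,S)\xrightarrow{\ \Theta\ }\Phi$$
sends $\kappa_w$ to $\sigma_w$, and it is onto.

For $k=\mathbb Z$, use the construction over $\mathbb Q$. The elements $\kappa_w$ with $w\in\mathbb Z^m$ are defined over $\mathbb Z$. Compose with the retraction of $\Phi$ onto the free factor generated by the corresponding $\sigma_w$. ∎

### 6.4. The standard commutator formula

Silvester [Si] proved that for a free algebra $F$ over a field, $K_2(n,F)$ is generated by Steinberg symbols. It is therefore central in $St(n,F)$. We use this result only in the next corollary.

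**Corollary 6.3.** *Let $n\ge4$, let $F=k\langle u_1,\dots,u_{n-1},v_1,\dots,v_{n-1}\rangle$ with $k$ a field, and let $I=(\sum v_iu_i)$. Then*
$$\big(E(n,F)\cap GL(n,F,I)\big)\big/E(n,F,I)$$
*maps onto a nonabelian free group. In particular, $[GL(n,F,I),E(n,F)]\ne E(n,F,I)$.*

*Proof.* The group $St(n,\Lambda)$ is the quotient of $St(n,F)$ by the normal closure of the elements $x_{ij}(r)$, $r\in I$. Let $C$ be the image of $K_2(n,F)$ in $St(n,\Lambda)$. Then
$$E(n,F)/E(n,F,I)\cong St(n,\Lambda)/C,$$
and the group in the statement corresponds to $K_2(n,\Lambda)/C$. The subgroup $C$ is central and $\Phi$ has trivial centre. So the surjection $K_2(n,\Lambda)\to\Phi$ factors through $K_2(n,\Lambda)/C$. ∎

## References

- [AK] Y. Algom-Kfir, *Strongly contracting geodesics in Outer space*, Geom. Topol. 15 (2011).
- [Ba] H. Bass, *K-theory and stable algebra*, Publ. Math. IHÉS 22 (1964).
- [BBF] M. Bestvina, K. Bromberg, K. Fujiwara, *Constructing group actions on quasi-trees and applications to mapping class groups*, Publ. Math. IHÉS 122 (2015); arXiv:1006.1939.
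- [BF] M. Bestvina, K. Fujiwara, *Bounded cohomology of subgroups of mapping class groups*, Geom. Topol. 6 (2002).
- [Co] P. M. Cohn, *On the structure of the $GL_2$ of a ring*, Publ. Math. IHÉS 30 (1966).
- [DGO] F. Dahmani, V. Guirardel, D. Osin, *Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces*, Mem. Amer. Math. Soc. 245 (2017); arXiv:1111.7048.
- [EJ] M. Ershov, A. Jaikin-Zapirain, *Property (T) for noncommutative universal lattices*, Invent. Math. 179 (2010).
- [Ge] V. N. Gerasimov, *The group of units of a free product of rings*, Mat. Sb. 134 (1987).
- [Go] I. Z. Golubchik, *On the general linear group over an associative ring*, Uspekhi Mat. Nauk 28:3 (1973).
- [HO] M. Hull, D. Osin, *Induced quasicocycles on groups with hyperbolically embedded subgroups*, Algebr. Geom. Topol. 13 (2013).
- [Mi] M. Mimura, *Superrigidity from Chevalley groups into acylindrically hyperbolic groups via quasi-cocycles*, J. Eur. Math. Soc. 20 (2018); arXiv:1502.03703.
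- [Os] D. Osin, *Acylindrically hyperbolic groups*, Trans. Amer. Math. Soc. 368 (2016); arXiv:1304.1246.
- [Pr] R. Preusser, *Reverse decomposition of unipotents over noncommutative rings I: General linear groups*, arXiv:1912.03536.
- [Si] J. R. Silvester, *On the $K_2$ of a free associative algebra*, Proc. London Math. Soc. (3) 26 (1973).
- [Tu] M. S. Tulenbaev, *Schur multiplier of the group of elementary matrices of finite order*, J. Soviet Math. 17 (1981).
- [vdK] W. van der Kallen, *Another presentation for Steinberg groups*, Indag. Math. 39 (1977).
- [Va] L. N. Vaserstein, *On the normal subgroups of $GL_n$ over a ring*, Lecture Notes in Math. 854, Springer, 1981.
- [VZ] N. Vavilov, Z. Zhang, *Inclusions among commutators of elementary subgroups*, arXiv preprint, November 2019.
- [Vo] E. Voronetsky, *Centrality of $K_2$-functor revisited*, arXiv:2004.08551.
- [We] M. Wendt, *On homotopy invariance for homology of rank two groups*, J. Pure Appl. Algebra 216 (2012).
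- [Wi] J. S. Wilson, *The normal and subnormal structure of general linear groups*, Proc. Cambridge Philos. Soc. 71 (1972).
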